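\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\bM}{\mathbf M}
\newcommand{\1}{\mathbf 1}
\newcommand{\St}{\mathrm{St}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bn}{\overline\nabla}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Hindered Settling of Brownian Suspensions in a Tube:\\ a Derivation of Kynch's Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ rigid Brownian spheres settling in a vertical tube of Stokes fluid. They interact through the exact many-body mobility matrix and through a hard core slightly larger than the spheres. We prove that, as $N\to\infty$, the concentration solves a sedimentation--diffusion equation for all times and at all volume fractions up to close packing. The hindered settling function is given by a variational formula and does not depend on the initial microstructure. If the P\'eclet number of the column is then sent to infinity, we obtain Kynch's conservation law, including its shocks and the growth of the sediment. For dilute suspensions in wide tubes we bound the amount of hindering from below.
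\end{abstract}

\section{Introduction}

A sphere of radius $R$, pulled by a unit force through an unbounded fluid of unit viscosity, has the Stokes velocity $V^{\St}=1/(6\pi R)$. Spheres in a suspension are slower. Kynch \cite{Kyn} postulated that their speed is a function $K(\rho)$ of the local concentration alone. In terms of the height $x$, this gives the conservation law
\begin{equation}\label{eq:kynch}
\partial_t\rho=\partial_x\big(\rho K(\rho)\big),
\end{equation}
which explains the fronts seen in batch settling and underlies the theory of settling tanks \cite{BCBT}. For colloids one adds the osmotic pressure $\Pi(\rho)$, see \cite{Bat76,AJR,DR}:
\begin{equation}\label{eq:sd}
\partial_t\rho=\partial_x\Big(K(\rho)\big(\partial_x\Pi(\rho)+G\rho\big)\Big).
\end{equation}
Here $G$ is the P\'eclet number of the column.

To our knowledge, neither equation has been derived from the motion of particles in a Stokes flow with a concentration-dependent $K$. The related rigorous results are of three kinds.
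\begin{enumerate}[leftmargin=3.4em]
\item[(Stat)] The configuration is \emph{prescribed} and one computes the instantaneous mean velocity. At volume fraction $\phi$, the hindering is of order $\phi^{1/3}$ for lattices \cite{Has} and of order $\phi$ for random suspensions \cite{Bat72}. Hillairet and H\"ofer \cite{HH} justified the first law for well-separated particles in a container. Duerinckx and Gloria constructed the mean settling speed of random suspensions \cite{DG22} and recently proved Batchelor's formula \cite{DG26}.
\item[(MF)] The particles move, but the suspension is \emph{dilute}. The limit is a transport--Stokes system \cite{Hof,Mec,HS}, in which hindering does not appear.
\item[(HL)] Particles move at positive density, but there is \emph{no fluid}. This is the theory of hydrodynamic limits \cite{GPV,Var,VY,FGW}. For continuum models with a configuration-dependent mobility, the diffusion matrix is studied in \cite{GGM} under Poisson statistics. A formal treatment of Brownian particles in a channel is given in \cite{BG}.
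\end{enumerate}
The results (Stat) show what stands in the way of Kynch's postulate: the settling speed depends on the microstructure, and not only on $\rho$. Moreover, each particle passes a macroscopic number of others while it settles, so the initial microstructure does not survive. One has to show that the dynamics selects a microstructure, and then find the velocity that goes with it.

In this paper we do so for Brownian particles in a long tube, and we derive \eqref{eq:sd} and \eqref{eq:kynch} with no smallness assumption on the volume fraction. As in \cite{HH}, the walls create the backflow and make the hydrodynamic interactions decay.

The system is of non-gradient type, and the proof follows the general scheme of \cite{GPV,Var}, phrased as a two-scale limit in the sense of \cite{All}. That scheme normally uses a sharp spectral gap for the conservative dynamics to characterize closed forms, see \cite{Var,VY,BS}. For dense hard spheres such a gap is not available, since a finite box can jam. We use instead that in a tube \emph{all particles above a given height can always be lifted}. The derivative of the free energy along this motion is a pressure field controlled by the dissipation, and it yields local equilibrium at all densities. The same motion, compensated by compressing the gaps of a reservoir, gives the characterization of closed forms.

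\subsection{Setting}

Fix $d>2R$ and a bounded convex open set $\omega\subset\R^2$ with
\begin{equation}\label{H0}\tag{H0}
\omega':=\{y\in\omega:\dist(y,\partial\omega)>d/2\}\neq\emptyset .
\end{equation}
The container is $\Omega=\omega\times(-d/2,\infty)$. The particles are $B_i=B_R(X_i)$, where $X_i=(y_i,z_i)$ and
\begin{equation}\label{H1}\tag{H1}
X\in\mathcal X_N:=\big\{X\in(\omega'\times(0,\infty))^N:\ |X_i-X_j|>d\text{ for }i\ne j\big\}.
\end{equation}
A separation of this kind is also assumed in \cite{HH,DG26}. Here it is a hard-core interaction, and $d-2R$ may be arbitrarily small.

Given forces $F=(F_i)$, let $u$ be the Stokes flow in $\Omega\setminus\bigcup\overline{B_i}$ that vanishes on $\partial\Omega$ and is rigid on each $B_i$, the particle $B_i$ being subject to the force $F_i$ and to no torque. The particle velocities $V_i(u)=\fint_{\partial B_i}u$ define the mobility matrix through $V=M(X)F$. Equivalently, $M$ is symmetric and
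\begin{equation}\label{eq:M}
F\cdot M(X)F=\max_{u\in H[X]}\Big(2\sum_iF_i\cdot V_i(u)-\int|\nabla u|^2\Big),
\end{equation}
where $H[X]$ consists of the divergence-free fields in $H^1_0(\Omega)$ whose symmetric gradient $D(u)$ vanishes on every $B_i$.

The thermal energy is $1$ and each particle has weight $G/N$, with $G>0$. We speed up time by $N^2$. The law $f_N(t)$ of the configuration then solves the Smoluchowski equation
\begin{equation}\label{eq:smol}
\partial_tf_N=N^2\dv\Big(M\big(\nabla f_N+\tfrac GNf_N\,\mathbf e\big)\Big)\quad\text{in }\mathcal X_N,\qquad\mathbf e=(e_3,\dots,e_3),
\end{equation}
with no flux through $\partial\mathcal X_N$. Precisely, let $\pi_N$ be the probability density on $\mathcal X_N$ proportional to $e^{-G\sum z_i/N}$. Then $f_N/\pi_N$ evolves by the Markov semigroup of the form $N^2\int\nabla h\cdot M\nabla h\,\pi_N$ with domain $H^1(\pi_N)$.

We are interested in the concentration per unit height and the cumulative mass,
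\[
\rho_N=\frac1N\sum_{i=1}^N\delta_{z_i/N},\qquad m_N(x)=\rho_N([0,x]).
\]
We write $\rho_N(t)$ and $m_N(t,x)$ when $X$ has law $f_N(t)$. The initial densities are symmetric, independent of $G$, and satisfy
\begin{equation}\label{H2}\tag{H2}
N!\,f_N(0)\le e^{C_0N}\1_{\{\max z_i\le C_0N\}},\qquad\rho_N(0)\to\rho_0\ \text{ narrowly in probability},
\end{equation}
for some $C_0$ and a deterministic $\rho_0$. The first condition allows any configuration of height $O(N)$, periodic or not, in which each centre is displaced at random within a ball of fixed small radius.

\subsection{Main results}

The function $\Pi$ is the equation of state of hard spheres of diameter $d$ in the tube, see Section \ref{sec:gibbs}. It is an increasing bijection from $[0,\rho_*)$ to $[0,\infty)$, where $\rho_*$ is the close-packing density. The function $K$ is defined in \eqref{eq:K} below. It is continuous on $(0,\rho_*)$, lies between two positive constants, and depends only on $\omega,R,d$. We put $q(\rho)=\rho K(\rho)$ and $q(0)=0$.

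A \emph{weak solution} of \eqref{eq:sd} is a narrowly continuous family of probability densities $\rho(t)$ on $(0,\infty)$ such that $\rho<\rho_*$ a.e., $\Pi(\rho)\in L^2(0,T;H^1(0,\infty))$ for all $T$, and $m(t,x)=\int_0^x\rho(t,\cdot)$ satisfies
\begin{equation}\label{eq:m}
\partial_tm=K(\rho)\big(\partial_x\Pi(\rho)+G\rho\big)
\end{equation}
in distributions. This includes the no-flux condition at the bottom.

\begin{thm}\label{th:hydro}
Assume \eqref{H0}--\eqref{H2}. Then \eqref{eq:sd} has a unique weak solution with initial datum $\rho_0$, and for every $t\ge0$
\[
\lim_{N\to\infty}\E\sup_{x\ge0}|m_N(t,x)-m(t,x)|=0 .
\]
\end{thm}

The proof also identifies the microstructure. On average in time and space, the configuration seen from a particle at height $Nx$ converges to the hard-sphere Gibbs measure of density $\rho(t,x)$, whatever it was initially. The distortion of this measure is of order $1/N$, but so is the force, and the distortion enters the formula for $K$.

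Kynch's theory describes the time scale $1/G$, on which a particle falls through the column.

\begin{thm}\label{th:kynch}
Assume in addition that $\rho_0\le\rho_1<\rho_*$. Fix $\kappa\ge\sup q/(\rho_*-\rho_1)$ and set
\[
q_\kappa(\rho)=\min\{\rho K(\rho),\kappa(\rho_*-\rho)\}\ \text{ on }(0,\rho_*),\qquad q_\kappa=0\ \text{ elsewhere}.
\]
Then there is a unique bounded Lipschitz viscosity solution of
\begin{equation}\label{eq:HJ}
\partial_t\bar m=q_\kappa(\partial_x\bar m)\ \text{ for }t,x>0,\qquad\bar m(t,0)=0,\qquad\bar m(0,x)=\int_0^x\rho_0,
\end{equation}
and for every $t\ge0$
\[
\lim_{G\to\infty}\lim_{N\to\infty}\E\sup_{x\ge0}|m_N(t/G,x)-\bar m(t,x)|=0 .
\]
At almost every point, $\bar\rho=\partial_x\bar m$ satisfies either $\bar\rho<\rho_*$ and $\partial_t\bar m=q(\bar\rho)$, or $\bar\rho=\rho_*$ and $\partial_t\bar m=0$.
\end{thm}

Being a viscosity solution is the integrated form of the entropy condition \cite{KR}. Thus $\bar\rho$ is Kynch's solution of \eqref{eq:kynch}, with a close-packed sediment at rest. The parameter $\kappa$ only serves to make the flux vanish continuously at $\rho_*$, and $\bar m$ does not depend on it.

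Our last result shows that $K$ does describe hindering.

\begin{thm}\label{th:hinder}
Let $\omega$ be a disc of radius $W$, and let $\phi=\frac43\pi R^3\rho/|\omega|$ be the volume fraction.
\begin{enumerate}[(i)]
\item There are $\phi_0,C>0$, depending only on $R$ and $d$, such that for $\phi\le\phi_0$ and $W\ge C$
\[
K\le V^{\St}\Big(1-\Big(\frac{3d^2}{2R^2}-1\Big)\phi+C\phi^2+\frac CW\Big).
\]
\item We have $\liminf_{W\to\infty}\liminf_{\phi\to0}K\ge V^{\St}$.
\end{enumerate}
\end{thm}

The coefficient of $\phi$ exceeds $5$. This is the part of Batchelor's value $6.55$ that remains when reflections between particles are dropped. We do not compute the exact coefficient.

We stress the limits of these results. The cross-section is arbitrary but fixed as $N\to\infty$, Brownian motion dominates at the scale of one particle, and the limits in Theorem \ref{th:kynch} are taken in order. Non-Brownian suspensions and the contact case $d=2R$ are not treated.

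\subsection{Organization of the remainder of the paper and notations}

Section \ref{sec:prelim} collects properties of the mobility matrix and of the Gibbs measures. In Section \ref{sec:K} we construct $K$ and characterize closed fields. Theorems \ref{th:hydro}, \ref{th:kynch} and \ref{th:hinder} are proved in Sections \ref{sec:hydro}, \ref{sec:kynch} and \ref{sec:wide}.

A configuration, finite or not, is \emph{admissible} if its centres lie in $\overline{\omega'}\times\R$ and are at distance at least $d$ from each other. Unless stated otherwise we label particles by increasing height, and we call $r_k=z_{k+1}-z_k$ the $k$th \emph{gap}. Let $n_0$ be the maximal number of centres in a closed slab of height $d$, so that $z_{k+n_0}>z_k+d$. In the coordinates $(y_k,r_k)$ we use two gradients,
\[
\nabla_k=(\nabla_{y_k},\partial_{r_{k-1}}-\partial_{r_k}),\qquad\bn_k=(\nabla_{y_k},\partial_{r_k}).
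\]
The first moves particle $k$ alone. In the second, $\partial_{r_k}$ lifts all particles above $k$. \emph{Increasing a gap preserves admissibility.} We write $\xi^z=\xi\cdot e_3$. Constants may depend on $\omega,R,d$ and on the pressure $P$ when it is fixed. In Section \ref{sec:hydro} they may also depend on $C_0,G,T$ and the test functions.

\section{Properties of the mobility matrix and of the Gibbs measures}\label{sec:prelim}

\subsection{Decay of hydrodynamic interactions}

Formula \eqref{eq:M} also defines $M$ for admissible configurations in the infinite tube $\omega\times\R$. Let $M_{jk}$ denote its $3\times3$ blocks.

\begin{lem}\label{lem:M}
The following holds in $\Omega$ and in $\omega\times\R$, uniformly in the configuration.
\begin{enumerate}[(i)]
\item $c|F|^2\le F\cdot MF\le C|F|^2$, where $c>0$ depends only on $R$ and $d$.
\item $|M_{jk}|\le Ce^{-|z_j-z_k|/C}$. In particular $M_{jk}$ decays exponentially in $|j-k|$.
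\item Suppose that, after vertical translations, $X^n\to X$ locally and the bottom, if there is one, recedes to $-\infty$. Then $M_{jk}(X^n)\to M_{jk}(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
The upper bound in (i) follows from the trace inequality and Poincar\'e's inequality in $\omega$. For the lower bound, test \eqref{eq:M} with fields supported in the disjoint balls $B_{d/2}(X_i)$ and equal to a small multiple of $F_i$ on $B_i$.

We use two standard corrections, based on Korn's inequality and the Bogovski\u{\i} operator \cite[Section III.3]{Gal}. First, a divergence-free field $w$ can be made rigid on $B_i$ by adding a divergence-free field in $H^1_0(B_{d/2}(X_i))$ of norm at most $C\|D(w)\|_{L^2(B_i)}$. Second, every $u\in H[X]$ has zero flux through each cross-section. We may therefore multiply it by a cut-off in $s<z<s+1$, restore the divergence in this slab, and then restore rigidity. This gives $u^s\in H[X]$ that vanishes below $S=\{s-d<z<s+1+d\}$, equals $u$ above $S$, and satisfies $\|\nabla u^s\|_{L^2(S)}\le C\|\nabla u\|_{L^2(S)}$.

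Let $u$ be generated by a force on a particle lying below $S$. Then $\int\nabla u:\nabla u^s=0$, so the energy of $u$ above $S$ is at most $C$ times its energy in $S$. Iteration gives exponential decay upwards. Since $M$ is symmetric, (ii) follows.

For (iii), take $F$ finitely supported. Weak limits of the maximizers for $X^n$ belong to $H[X]$, so $\limsup F\cdot M(X^n)F\le F\cdot M(X)F$. By the second correction, compactly supported fields are dense in $H[X]$. By the first, each of them is a strong limit of elements of $H[X^n]$. This gives the opposite inequality, and we conclude by polarization.
\end{proof}

\subsection{Gibbs measures and the equation of state}\label{sec:gibbs}

Let $\X$ be the compact space of admissible sequences $\sigma=(y_k,r_k)_{k\in\mathbb Z}$ with $r_k\in[0,\infty]$, and let $\tau_k$ be the shifts. Given the other coordinates, $r_k$ has a smallest admissible value $\underline r_k\in[0,d]$, which is a continuous function of finitely many of them. By ``the particles $a,\dots,b$'' we mean the coordinates $y_a,\dots,y_b,r_a,\dots,r_{b-1}$. For a finite set $B\subset\mathbb Z$, we let $\bar B=B\cup(B-1)$ index the adjacent gaps.

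Fix $P>0$. Let $\nu_n$ be the probability measure on admissible configurations of the particles $1,\dots,n$ with density $Z_n(P)^{-1}e^{-P(z_n-z_1)}$. A probability measure on $\X$ is \emph{Gibbs at pressure $P$} if, for each finite interval $B$, the conditional law of $(y_k)_{k\in B}$ and $(r_k)_{k\in\bar B}$ has density proportional to $e^{-P\sum_{\bar B}r_k}$ on the admissible set.

Group the particles into windows of $n_0$ consecutive ones. Only adjacent windows interact. Integrating out the gap between two windows gives a transfer kernel with values in $[e^{-Pd}/P,1/P]$. The Perron--Frobenius theory of such kernels \cite{Bir} gives the following classical facts.
\begin{enumerate}[(G1),leftmargin=3em]
\item There is a unique Gibbs measure $\mu_P$. It is shift invariant and narrowly continuous in $P$. The windows form a Markov chain whose $j$-step transition density, with respect to the stationary law, is $1+O(e^{-cj})$ uniformly.
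\item The limit of $n^{-1}\log Z_n(P)$ is analytic in $P$. Its derivative is $-\ell(P)$, where $\ell(P)=\int r_0\dd\mu_P$, and $-\ell'(P)=\lim n^{-1}\Var_{\nu_n}(z_n-z_1)$.
\end{enumerate}
Two more facts follow directly from the Gibbs property.
\begin{enumerate}[(G1),leftmargin=3em,start=3]
\item The law of the particles $1,\dots,n$ has a density between $e^{-2Pd}$ and $e^{2Pd}$ with respect to $\nu_n$. Given $r_0,r_n>d$, these particles have law $\nu_n$ and are independent of the other coordinates.
\item Given the other coordinates, $r_k-\underline r_k$ is exponential with parameter $P$. Given the set of gaps that exceed $d$ and all remaining coordinates, the excesses $r_k-d$ of these gaps are independent exponentials with parameter $P$.
\end{enumerate}
By (G4) and its analogue for $\nu_n$, we have $1/P\le\ell\le d+1/P$ and $-\ell'\ge e^{-Pd}/P^2$. Also $\ell\ge d/n_0$. Hence $1/\ell$ increases from $0$ to a finite limit $\rho_*$, with derivative at least $e^{-Pd}(1+Pd)^{-2}$. We define $\Pi$ as its inverse, with $\Pi(0)=0$. It is locally Lipschitz on $[0,\rho_*)$.

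\begin{lem}\label{lem:char}
Let $\lambda$ be a probability measure on $\X$. Assume that for every $k$, given the other coordinates, $r_k-\underline r_k$ is exponential with parameter $P$, and $y_k$ is uniform on $\omega'$ whenever $r_{k-1},r_k>d$. Then $\lambda=\mu_P$.
\end{lem}

\begin{proof}
Fix an interval $B$. Resample the gaps in $\bar B$ one by one, and then resample those $y_k$, $k\in B$, whose two adjacent gaps exceed $d$. This Markov kernel preserves both the conditional law of $\lambda$ and the Gibbs conditional law. With probability at least $e^{-Pd|\bar B|}$ all new gaps exceed $d$, and then the outcome does not depend on the starting point. By Doeblin's criterion the two laws agree.
\end{proof}

\subsection{Poincar\'e type inequalities}

Until the end of Section \ref{sec:K}, the symbols $\E$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\mu_P$. For $B$ finite, let $F^B$ be the function obtained from $F$ by integrating $y_k$, $k\in B$, against the uniform law on $\omega'$, and $r_k$, $k\in\bar B$, against the law of $d+\mathrm{Exp}(P)$.

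\begin{lem}\label{lem:poinc}
Let $F$ be an $H^1$ function of finitely many coordinates.
\begin{enumerate}[(i)]
\item With $C$ depending also on $|B|$, we have $\|F-F^B\|^2\le C\sum_{k\in\bar B}\|\bn_kF\|^2$. Moreover, $F\mapsto F^B$ is bounded on $L^2(\mu_P)$.
\item $\Var F\le C\sum_k\|\bn_kF\|^2$, with $C$ independent of the number of coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O_s$ add $s$ to all gaps in $\bar B$. It maps $\mu_P$ to a measure bounded by $e^{Ps|\bar B|}\mu_P$. Integrating over $s\in(0,d)$ bounds $\|F-F\circ O_d\|^2$ by the right-hand side in (i). The image of $O_d$ lies in the event that all these gaps exceed $d$. On this event $F^B$ is a conditional expectation of $F$ with respect to a product of uniform and exponential laws, which satisfies a Poincar\'e inequality. Since $F^B\circ O_d=F^B$, we get (i).

For (ii) we use the martingale method of \cite{LY}. Let $l$ be a large multiple of $n_0$, let $\mathcal F_i$ be generated by the particles up to $il$, and put $D_i=\E[F|\mathcal F_i]-\E[F|\mathcal F_{i-1}]$. Take $B=((i-1)l,(i+1)l-n_0]$. By the Markov property, $H=\E[F^B|\mathcal F_{i+1}]$ depends only on $\mathcal F_{i-1}$ and on the window ending at $(i+1)l$. For $l$ large, (G1) therefore gives
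\[
\big\|\E[H|\mathcal F_i]-\E[H|\mathcal F_{i-1}]\big\|\le\tfrac14\big\|H-\E[H|\mathcal F_{i-1}]\big\| .
\]
Hence $\|D_i\|\le\frac54\|F-F^B\|+\frac14\|D_i+D_{i+1}\|$. Take the $\ell^2$ norm in $i$, absorb the last term, and use (i) together with $\Var F=\sum\|D_i\|^2$.
\end{proof}

\section{Construction of the hindered settling function}\label{sec:K}

We regard $\xi\in L^2(\mu_P;\R^3)$ as a stationary field that assigns the vector $\xi_k=\xi\circ\tau_k$ to particle $k$. By Lemma \ref{lem:M} and stationarity, $\bM\xi=\sum_kM_{0k}\xi_k$ defines a symmetric operator with $c\le\bM\le C$, uniformly in $P$.

Let $\mathcal T$ be the space of bounded Lipschitz functions of finitely many coordinates, with gradient continuous outside a closed null set, that are invariant under the exchange of $y_k$ and $y_{k+1}$ when $r_k=0$. The last condition makes them continuous when two particles pass each other. For $F\in\mathcal T$ put $\mathcal DF=\sum_k\nabla_0(F\circ\tau_k)$, and let $\mathcal E$ be the closure of these fields in $L^2(\mu_P;\R^3)$. Since $\sum_k(\nabla_kF)^z=0$, the constant field $e_3$ is orthogonal to $\mathcal E$. For $P=\Pi(\rho)$ we define
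\begin{equation}\label{eq:K}
K(\rho)=\min_{\xi\in e_3+\mathcal E}\langle\xi,\bM\xi\rangle .
\end{equation}

Next we define closed fields. For $n\ge1$, call \emph{exterior data} the height $h=z_{n+1}-z_0$ together with $(y_k)_{k\notin[1,n]}$ and $(r_k)_{k\notin[0,n]}$. Given these data, and with $z_0=0$, the centres $X_1,\dots,X_n$ are uniformly distributed. If we allow all labellings, their range contains the open set
\[
U_{n,h}=\big\{X\in(\omega'\times(d,h-d))^n:\ |X_i-X_j|>d\text{ for }i\neq j\big\}.
\]
We call $\xi$ \emph{closed} if, for all $n$ and almost all exterior data, $(\xi_1,\dots,\xi_n)$ is the gradient of a symmetric function $u\in H^1_{loc}(U_{n,h})$. By de Rham's lemma \cite[Lemma III.1.1]{Gal}, this is equivalent to
\begin{equation}\label{eq:closed}
\E\Big[\psi\sum_{k=1}^na_k(X_1,\dots,X_n)\cdot\xi_k\Big]=0
\end{equation}
for all permutation-equivariant divergence-free $a\in C_c^\infty(U_{n,h_0})$ and all bounded continuous functions $\psi$ of finitely many exterior data that vanish for $h\le h_0$. Countably many such tests suffice, the same ones for all $P$. The same is true for orthogonality to $\mathcal E$.

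The field $e_3$ and the elements of $\mathcal E$ are closed. The converse is the analogue of Varadhan's lemma \cite{Var}.

\begin{prop}\label{pro:closed}
For every $P>0$, each closed field $\xi$ with $\E\xi^z=0$ belongs to $\mathcal E$.
\end{prop}

The proof is postponed to Section \ref{sec:closed}.

\subsection{Properties of $K$}

We will use the following form of weak compactness.
\begin{itemize}[leftmargin=3em]
\item[(W)] Let $\PP_n\to\PP$ narrowly on a Polish space, and let $\xi^n$ be bounded in $L^2(\PP_n)$. Along a subsequence there is $\xi\in L^2(\PP)$ such that $\int\Phi_n\cdot\xi^n\dd\PP_n\to\int\Phi\cdot\xi\dd\PP$ whenever the $\Phi_n$ are uniformly bounded and $\Phi_n(w_n)\to\Phi(w)$ for $\PP$-a.e.\ $w$ and all $w_n\to w$.
\end{itemize}
To see this, pass to the limit in the joint law of $(w,\xi^n(w))$ and take the conditional mean given $w$.

\begin{prop}\label{pro:K}
\begin{enumerate}[(i)]
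\item $\langle e_3,\bM^{-1}e_3\rangle^{-1}\le K\le\langle e_3,\bM e_3\rangle$.
\item If $\xi$ is closed and $\bM\xi\perp\mathcal E$, then $\E(\bM\xi)^z=K\,\E\xi^z$.
\item $K$ is continuous on $(0,\rho_*)$.
\end{enumerate}
\end{prop}

The bounds in (i) are the settling speeds of a fixed and of a free equilibrium suspension, in the terminology of \cite{Saf}. The upper one is the type of quantity studied in (Stat).

\begin{proof}
The minimizer $\xi^*$ in \eqref{eq:K} is the only element of $e_3+\mathcal E$ with $\bM\xi^*\perp\mathcal E$, and $K=\langle e_3,\bM\xi^*\rangle$. The lower bound in (i) follows from $\langle e_3,\xi^*\rangle=1$ and the Cauchy--Schwarz inequality. The upper bound is the choice $\xi=e_3$. In (ii), Proposition \ref{pro:closed} gives $\xi\in(\E\xi^z)e_3+\mathcal E$, hence $\xi=(\E\xi^z)\xi^*$.

For (iii), let $P_n\to P$ and apply (W) to the minimizers. By Lemma \ref{lem:M}, we can pass to the limit in \eqref{eq:closed}, in $\langle\mathcal DF,\bM\xi^*\rangle=0$, in $\langle e_3,\xi^*\rangle=1$ and in $\langle e_3,\bM\xi^*\rangle$. By (ii), the limit of the last quantity is the value of $K$ at pressure $P$.
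\end{proof}

\subsection{Proof of Proposition \ref{pro:closed}}\label{sec:closed}

Let $v\perp\mathcal E$. If $H\in\mathcal T$ depends only on the particles $1,\dots,n$, then $\sum_{k=1}^n\langle v_k,\nabla_kH\rangle=\langle v,\mathcal DH\rangle=0$. Therefore
\begin{equation}\label{eq:goal}
|\langle v,\xi\rangle|\le\|v\|\,\frac1n\sum_{k=1}^n\|\xi_k-\nabla_kH\| ,
\end{equation}
and it suffices to make the right-hand side arbitrarily small. Note that a bounded number of the terms may be as large as $o(n)$.

Let $l=\lfloor\sqrt n\rfloor$. For $2l<k<n-2l$, let $\tilde\xi_k$ be the conditional expectation of $\xi_k$ given the particles $k-l,\dots,k+l$. For the other $k$, let $\tilde\xi_k=0$. The functions $|\tilde\xi_k|^2$ are uniformly integrable. As $n\to\infty$,
\begin{equation}\label{eq:erg}
\frac1n\sum_{k=1}^n\|\xi_k-\tilde\xi_k\|^2\to0,\qquad\frac1n\Big\|\max_{j\le n}\Big|\sum_{i=1}^j\xi_i^z\Big|\Big\|\to0 .
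\end{equation}
The second limit follows from $\E\xi^z=0$ and the mean ergodic theorem, by cutting the sum into pieces of a large fixed length.

Put $\Delta=(z_n-z_1-n\ell(P))/\sqrt n$, so that $\E\Delta^2\le C$ by (G1). We fix a large number $A$, let $n\to\infty$, and finally let $A\to\infty$.

\step{Step 1: A potential with small pressure.}
The potentials of $\xi$ are only defined at fixed total height. We let the height of the particles $1,\dots,n$ vary by attaching a compressible reservoir.

Condition $\mu_P$ on $r_0,r_n>d$. Let $X$ denote the particles $1,\dots,n$ and $\zeta$ all other coordinates. They are independent by (G3). Let $n=k_1<\dots<k_{n+1}$ be the first $n+1$ indices $k\ge n$ with $r_k>d$, and set
\[
s_i=r_{k_i}-d\quad(1\le i\le n),\qquad S=\sum_{i=1}^ns_i .
\]
By (G4), $S$ has the Gamma law with parameters $(n,P)$. It is independent of the ratios $s_i/S$ and of all remaining variables. For $C_1$ large, the event
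\[
\mathcal G=\{|S-n/P|\le\sqrt n,\ k_{n+1}\le C_1n\}
\]
has probability bounded from below.

For $|\Delta|<2A$ and $\zeta\in\mathcal G$, let $\Theta(X,\zeta)$ be the configuration in which $S$ is replaced by $S-\sqrt n\,\Delta(X)$, while the ratios $s_i/S$ and everything else are unchanged. On this range the Gamma density changes by a bounded factor. So, for $n$ large,
\begin{equation}\label{eq:dom}
\text{the law of $\Theta$ on }\{|\Delta|<2A\}\times\mathcal G\text{ is at most }C_A\,\mu_P .
\end{equation}
When $X$ varies, the particles above $k_n$ do not move relative to particle $0$. Hence the exterior data of the particles $1,\dots,k_{n+1}$ depend only on $\zeta$, and these particles stay in the corresponding set $U_{k_{n+1},h}$. Let $u$ be the potential of $\xi$ on this set, and put
\[
F(X)=u(\Theta(X,\zeta)).
\]
For fixed indices $k_i$ and fixed exterior data, $(X,\zeta)\mapsto\Theta$ is a locally bi-Lipschitz change of variables. By Fubini's theorem, for a.e.\ $\zeta$ the function $F$ is symmetric, belongs to $H^1_{loc}(\{|\Delta|<2A\})$, and obeys the chain rule:
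\[
\nabla_kF=\xi_k(\Theta)\ \ (1<k<n),\qquad\nabla_{y_k}F=\xi_k(\Theta)-\xi_k^z(\Theta)e_3,\qquad\partial_{r_k}F=\sum_{j>k}\alpha_j\,\xi^z_j(\Theta)\ \ (k<n).
\]
Here $\alpha_j=1$ for $j\le n$, $\alpha_j=1-(s_1+\dots+s_i)/S$ for $k_i<j\le k_{i+1}$, and $\alpha_j=0$ for $j>k_n$. Since $\alpha_j$ is nonincreasing, summation by parts gives
\[
|\partial_{r_k}F|\le2\max_{j\le C_1n}\Big|\sum_{i=1}^j\xi_i^z(\Theta)\Big| .
\]
Moreover $\tilde\xi_k(\Theta)=\tilde\xi_k(X)$. By \eqref{eq:erg}, \eqref{eq:dom} and (G3), the average over $\zeta\in\mathcal G$ of
\[
\mathcal R=\frac1n+\E\Big[\1_{|\Delta|<2A}\Big(\frac1n\sum_{1<k<n}|\nabla_kF-\tilde\xi_k|^2+\frac1{n^2}\max_k|\bn_kF|^2\Big)\Big]
\]
tends to zero, where the expectation is over $X$. For each $n$ we fix one $\zeta$, in such a way that $\mathcal R\to0$.

\step{Step 2: Truncation.}
Let $\chi$ be a function of $\Delta$ with values in $[0,1]$, equal to $1$ for $|\Delta|\le A$, supported in $|\Delta|<2A$, and with slope at most $2/A$. Since $\partial_{r_k}\Delta=n^{-1/2}$ for $1\le k<n$, we have $\sum_k|\bn_k\chi|^2\le4/A^2$.

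Subtract from $F$ a median of its law conditioned on $\{|\Delta|\le A\}$. Put $L=\mathcal R^{1/4}n^{3/2}$. Lemma \ref{lem:poinc}(ii) gives
\[
\Var\big(\chi\min\{1,F_\pm/L\}\big)\le C A^{-2}+Cn^3\mathcal RL^{-2}=CA^{-2}+o(1).
\]
Each of these two functions vanishes with probability at least $1/4$, so its second moment is at most four times its variance. Consequently the event $\mathcal S=\{|\Delta|\le A,\ |F|<L\}$ satisfies $\mu_P(\mathcal S^c)\le CA^{-2}+o(1)$.

Set $H=\chi\max\{-L,\min\{F,L\}\}$. For $1<k<n$ we have $\nabla_k\chi=0$, because $\Delta$ depends only on $z_1$ and $z_n$. Hence
\[
|\nabla_kH-\tilde\xi_k|\le\1_{|\Delta|<2A}|\nabla_kF-\tilde\xi_k|+\1_{\mathcal S^c}|\tilde\xi_k| .
\]
For all $k$ we have $|\bn_kH|\le\1_{|\Delta|<2A}|\bn_kF|+L/\sqrt n$. By uniform integrability,
\begin{equation}\label{eq:H}
\limsup_{n\to\infty}\frac1n\sum_{1<k<n}\|\nabla_kH-\tilde\xi_k\|^2\le\varepsilon(A),\qquad\max_k\|\bn_kH\|=o(n),
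\end{equation}
where $\varepsilon(A)\to0$ as $A\to\infty$.

\step{Step 3: Smoothing.}
For fixed $n$, view $H$ as a bounded, compactly supported $H^1$ function on the open set of labelled configurations with $y_i\in\omega'$, $|X_i-X_j|>d$ and $\sum z_i=0$. We claim that it can be approximated in $H^1$ by smooth functions.

The sets $\{z_i=z_j,\ |y_i-y_j|=d\}$ have codimension two. By a logarithmic cut-off we may assume that $H$ vanishes near them. At any other boundary point, fix $y_*\in\omega'$ and move $X_i$ in the direction $(\epsilon(y_*-y_i),z_i)$. For small $\epsilon>0$ this strictly opens every contact between particles, and by convexity it moves the particles away from the wall. So the segment condition holds there, and the claim follows by the usual translation and mollification argument \cite[Theorem 3.22]{AF}. After symmetrizing, we may assume that $H$ is smooth and symmetric, has compact support, and satisfies \eqref{eq:H}.

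\step{Step 4: The two ends.}
The function $H$ is not yet in $\mathcal T$, since it jumps when particle $1$ passes particle $0$, or $n$ passes $n+1$. We average over the position of the cut, as in \cite{GGM}. For $2\le a\le n_0+1$ and $n-n_0\le b\le n-1$, let
\[
w_{ab}=\frac1d\,\big|\{s\in(0,d):\ z_{a-1}\le z_1+s<z_a,\ z_b<z_n-s\le z_{b+1}\}\big| .
\]
These weights sum to one. They are piecewise affine, uniformly Lipschitz functions of the first and last $n_0$ gaps, and $w_{ab}=0$ if $r_{a-1}=0$ or $r_b=0$. Put
\[
\hat H=\sum_{a,b}w_{ab}H^{B(a,b)},\qquad B(a,b)=[1,a)\cup(b,n].
\]
Each $H^{B(a,b)}$ is a symmetric function of the particles $a,\dots,b$ only. Hence $\hat H\in\mathcal T$.

If $n_0+1<k<n-n_0$, then $\nabla_k\hat H-\tilde\xi_k=\sum w_{ab}(\nabla_kH-\tilde\xi_k)^{B(a,b)}$. By Lemma \ref{lem:poinc}(i), its norm is at most $C\|\nabla_kH-\tilde\xi_k\|$. For the $2n_0+2$ other indices we write
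\[
\nabla_k\hat H=\sum_{a,b}w_{ab}\nabla_kH^{B(a,b)}+\sum_{a,b}(\nabla_kw_{ab})\big(H^{B(a,b)}-H\big).
\]
By the same lemma, the norm of this is at most $C\max_j\|\bn_jH\|=o(n)$. Inserting $\hat H$ in \eqref{eq:goal} and using \eqref{eq:erg} and \eqref{eq:H}, we obtain $|\langle v,\xi\rangle|\le C\|v\|\varepsilon(A)^{1/2}$ with $C$ independent of $A$. Hence $\langle v,\xi\rangle=0$. \qed

\section{Derivation of the sedimentation--diffusion equation}\label{sec:hydro}

Fix $G$ and $T$. Define the rescaled entropic force and the total force by
\[
\eta=-N\nabla\log f_N,\qquad b=\eta-G\mathbf e,
\]
and write $|\eta|_N^2=\frac1N\sum_k|\eta_k|^2$. In this section $\E_N$ is the expectation when $t$ is uniform in $(0,T)$ and $X$ has law $f_N(t)$.

The normalizing constant of $\pi_N$ is at most $(|\omega'|N/G)^N$, so \eqref{H2} gives $f_N(0)/\pi_N\le e^{CN}$. The entropy dissipation inequality for the semigroup then reads $\E_N[b\cdot Mb]\le CN$. By Lemma \ref{lem:M}(i),
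\begin{equation}\label{eq:diss}
\E_N\big[|\eta|_N^2+|b|_N^2+|Mb|_N^2\big]\le C .
\end{equation}
In particular $f_N(t)\in W^{1,1}(\mathcal X_N)$ for a.e.\ $t$. For Lipschitz functions $\Phi(t,X)$, equation \eqref{eq:smol} gives
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int\Phi f_N=\int\big(\partial_t\Phi+N\nabla\Phi\cdot Mb\big)f_N .
\end{equation}

A \emph{cylinder function} is a function $\Psi(t,\rho)=\psi(t,\int\varphi_1\dd\rho,\dots,\int\varphi_j\dd\rho)$ with $\psi\in C_c^\infty((0,T)\times\R^j)$ and $\varphi_i'\in C_c^\infty(0,\infty)$. Note that $\nabla_k\Psi(t,\rho_N)=O(N^{-2})$.

By \eqref{eq:diss} and \eqref{eq:weak}, the expectation of $\int x\dd\rho_N(t)$ is bounded on $[0,T]$. Likewise, the expectations of smooth functions of finitely many $\int\varphi_i\dd\rho_N(t)$ are uniformly $\frac12$-H\"older in $t$. So along a subsequence the law of $\rho_N(t)$ converges, for every $t\in[0,T]$, to a narrowly continuous curve $\mathfrak m_t$ with $\mathfrak m_0=\delta_{\rho_0}$. Every $\rho$ in the support of $\mathfrak m_t$ has a density bounded by $n_0/d$.

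Let $\tau_kX\in\X$ be the configuration seen from particle $k$, completed by infinite gaps. Let $\PP_N$ be the law of $(t,\rho_N,z_k/N,\tau_kX)$ when $k$ is uniform in $\{1,\dots,N\}$.

\begin{prop}\label{pro:limit}
Along a further subsequence the following holds.
\begin{enumerate}[(i)]
\item For a.e.\ $t$ and $\mathfrak m_t$-a.e.\ $\rho$ we have $\rho<\rho_*$ a.e., and $\int_0^T\!\int\|\Pi(\rho)\|_{H^1}^2\dd\mathfrak m_t\dd t<\infty$. Moreover,
\[
\PP_N\to\PP:=T^{-1}\mathrm dt\ \mathfrak m_t(\mathrm d\rho)\ \rho(x)\mathrm dx\ \mu_{\Pi(\rho(x))}(\mathrm d\sigma).
\]
\item For every cylinder function $\Psi$ and every $\varphi\in C_c^\infty(0,\infty)$,
\[
\E_N\Big[\frac\Psi N\sum_k\varphi\Big(\frac{z_k}N\Big)(Mb)_k^z\Big]\to-\frac1T\int_0^T\!\!\int\Psi\int_0^\infty\varphi\,K(\rho)\big(\partial_x\Pi(\rho)+G\rho\big)\dd x\dd\mathfrak m_t\dd t .
\]
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:limit}.

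\subsection{Proof of Theorem \ref{th:hydro}}

Let $\mathcal A(\rho)=\int_0^\rho K\Pi'$. For $\rho<0$ put $\mathcal A(\rho)=\rho$ and $q(\rho)=0$. Then $\mathcal A$ is a locally Lipschitz increasing bijection from $(-\infty,\rho_*)$ to $\R$, and $q$ is bounded and continuous. Equation \eqref{eq:m} becomes
\begin{equation}\label{eq:mA}
\partial_tm=\partial_x\mathcal A(\partial_xm)+Gq(\partial_xm).
\end{equation}
Since $K$ is only known to be continuous, we prove the comparison principle that we need.

\begin{lem}\label{lem:comp}
Let $Q=(t_1,t_2)\times I$ be a bounded rectangle. Let $m_1,m_2\in H^1(Q)\cap C(\overline Q)$ satisfy $\partial_xm_i<\rho_*$ a.e.\ and $\mathcal A(\partial_xm_i)\in L^2(t_1,t_2;H^1(I))$. Assume that $m_1$ is a subsolution and $m_2$ a supersolution of \eqref{eq:mA} almost everywhere. If $m_1\le m_2$ on the parabolic boundary of $Q$, then $m_1\le m_2$ in $Q$.
\end{lem}

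\begin{proof}
Put $a_i=\partial_xm_i$ and $J=(a_1-a_2)(\mathcal A(a_1)-\mathcal A(a_2))\ge0$. Given $\epsilon,\Lambda>0$, uniform continuity of $q$ on compact sets yields a constant $C'$ with
\[
|q(a_1)-q(a_2)|\le\epsilon+C'J\qquad\text{whenever }|\mathcal A(a_2)|\le\Lambda .
\]
Let $E_\Lambda$ be the set of times at which $\|\mathcal A(a_2)\|_{L^\infty(I)}>\Lambda$, and let
\[
w=m_1-m_2-G\int_{t_1}^t\big(\epsilon+(\sup q)\1_{E_\Lambda}\big).
\]
Test the inequality for $w$ with $\beta(w)$, where $\beta(s)=(e^{GC's}-1)_+$. If $\mathcal B$ is the primitive of $\beta$ that vanishes at $0$, then
\[
\frac{\mathrm d}{\mathrm dt}\int_I\mathcal B(w)\le\int_I\big(GC'\beta(w)-\beta'(w)\big)J\le0 .
\]
So $w\le0$. Now let $\epsilon\to0$ and $\Lambda\to\infty$, noting that $|E_\Lambda|\to0$.
\end{proof}

The cumulative mass of a weak solution tends to $1$ as $x\to\infty$, uniformly for $t\le T$. Applying the lemma on long intervals, after adding a small constant, we see that weak solutions are unique.

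Choose countably many $\varphi_i$ whose derivatives are dense in $C_c^\infty(0,\infty)$. They embed the set of probability densities into $\R^{\mathbb N}$. By \eqref{eq:weak} and Proposition \ref{pro:limit}, the image of $\mathfrak m_t$ solves the continuity equation, tested with cylinder functions, for the Borel vector field
\[
c_i(\rho)=-\int_0^\infty\varphi_i'\,K(\rho)\big(\partial_x\Pi(\rho)+G\rho\big)\dd x .
\]
Each $c_i$ is integrable with respect to $\mathrm d\mathfrak m_t\dd t$. The superposition principle \cite[Theorem 7.1]{AT} states that under these conditions the $\mathfrak m_t$ are the time marginals of a probability measure concentrated on the integral curves of $(c_i)$.

By Fubini's theorem and Proposition \ref{pro:limit}(i), almost every such curve satisfies $\Pi(\rho)\in L^2(0,T;H^1)$ and \eqref{eq:m}. Then $\partial_tm\in L^2((0,T)\times(0,\infty))$, so the curve is a narrowly continuous family of probability densities. It is therefore a weak solution with datum $\rho_0$. This proves existence, and uniqueness gives $\mathfrak m_t=\delta_{\rho(t)}$. The whole sequence thus converges in probability. The convergence of $m_N(t,\cdot)$ is uniform because these are distribution functions with a continuous limit. \qed

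\subsection{Proof of Proposition \ref{pro:limit}}\label{sec:limit}

\step{Step 1: The pressure field.}
Use the coordinates $(y_k,r_k)$ on $\mathcal X_N$, with $z_0=0$ for the bottom. Define
\[
p_N(x)=\frac1N\sum_{j:\,z_j>Nx}\eta_j^z,\qquad p_{N,k}=p_N(z_k/N).
\]
Then $\partial_{r_k}f_N=-p_{N,k}f_N$. The admissible values of $r_k$ form a half-line. Hence, if $\Phi$ is bounded, Lipschitz in $r_k$, and vanishes at the end of this half-line,
\begin{equation}\label{eq:ibp}
\E_N[\partial_{r_k}\Phi]=\E_N[p_{N,k}\Phi].
\end{equation}
By the Cauchy--Schwarz inequality and the hard-core condition,
\[
|p_N|\le|\eta|_N,\qquad|p_N(x)-p_N(x')|\le C|\eta|_N\big(|x-x'|+N^{-1}\big)^{1/2}.
\]
Moreover, for $\varphi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{eq:peta}
\int\varphi'p_N\dd x=\frac1N\sum_k\varphi(z_k/N)\,\eta_k^z ,
\end{equation}
and this is at most $|\eta|_N\|\varphi\|_{L^2(\rho_N)}$.

Let $Y_N=\frac1N\sum_k\delta_{(z_k/N,\tau_kX)}$. Along a subsequence, $(t,Y_N,p_N)$ converges in law to some $(t,Y,p)$, with locally uniform convergence in the last entry. By \eqref{eq:diss}, $\|p\|_\infty^2+\|\partial_xp\|_{L^2}^2$ has finite expectation. The same then holds for
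\[
P=\E[\,p\mid t,Y].
\]

Write $Y=\rho(x)\mathrm dx\,\lambda_x(\mathrm d\sigma)$. Below height $CN$ only $O(\sqrt N)$ gaps exceed $\sqrt N$, so $\lambda_x$ is shift invariant. The gaps are disjoint vertical intervals, so
\begin{equation}\label{eq:fill}
\rho(x)\int r_0\dd\lambda_x\le1 .
\end{equation}
In particular all gaps are finite $\lambda_x$-almost surely.

In Steps 2 and 3, $\Psi$ denotes a smooth bounded function of $t$ and of finitely many integrals $\int g\dd Y_N$. Here $g$ is smooth, has bounded support in $x$, depends on finitely many coordinates of $\sigma$, and is constant in each gap when that gap is large. Such functions generate the $\sigma$-field of $(t,Y)$, and $\bn_k\Psi=O(1/N)$ uniformly in $k$.

\step{Step 2: Local equilibrium.}
Let $s=r_0-\underline r_0$, let $\theta(s)=1-e^{-us}$ with $u>0$, and let $g$ be a continuous function of finitely many coordinates other than $r_0$. Apply \eqref{eq:ibp} to $\Phi=\Psi\,\varphi(z_k/N)\,(\theta(s)g)(\tau_kX)$ and average over $k$. All terms are uniformly integrable by \eqref{eq:diss}, and the limit is
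\[
\E\Big[\Psi\int\varphi(x)\big(\theta'(s)-p(x)\theta(s)\big)g\dd Y\Big]=0 .
\]
We may replace $p$ by $P$. Using countably many test functions, we find that almost surely, for $\rho$-a.e.\ $x$ and all $u$ and $g$,
\[
(u+P(x))\int e^{-us}g\dd\lambda_x=P(x)\int g\dd\lambda_x .
\]
Taking $g=1$ and using $s<\infty$ shows that $P(x)>0$. The identity then says that $s$ is exponential with parameter $P(x)$ and independent of the other coordinates.

Next let $g$ be continuous, depend on finitely many coordinates, and vanish unless $r_{-1},r_0>d$. On this event $y_0$ ranges over all of $\omega'$. Poincar\'e's inequality in $L^1(\omega')$, applied to $\Psi f_N$ in the variable $y_k$, gives
\[
\Big|\E_N\Big[\Psi\varphi(z_k/N)\Big(g-\fint_{\omega'}g\dd y_0\Big)(\tau_kX)\Big]\Big|\le\frac CN\big(1+\E_N|\eta_k|\big).
\]
After averaging over $k$, the right-hand side tends to zero. So under $\lambda_x$ the variable $y_0$ is conditionally uniform on this event. By shift invariance and Lemma \ref{lem:char},
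\begin{equation}\label{eq:le}
\lambda_x=\mu_{P(x)}\qquad\text{for $\rho$-a.e.\ }x .
\end{equation}

\step{Step 3: Identification of the pressure.}
We show that there is no vacuum where $P\ne0$. Let $\theta$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. For $\Lambda>d$ and $0\le k<N$, apply \eqref{eq:ibp} to
\[
\Phi_k=\Psi\,\theta(r_k/\Lambda)\int_{z_k/N}^{z_{k+1}/N}\varphi\dd x .
\]
At most $CN/\Lambda$ gaps longer than $\Lambda$ lie below height $CN$. Therefore $\sum_k|\partial_{r_k}\Phi_k|\le C/\Lambda+C/N$. On the other hand, $p_N$ equals $p_{N,k}$ on the $k$th gap and vanishes above the top particle. So, up to an error that tends to zero in expectation,
\[
\sum_kp_{N,k}\Phi_k=\Psi\Big(\int\varphi\,p_N\dd x-\int\varphi\,p_N\,r_0\big(1-\theta(r_0/\Lambda)\big)\dd Y_N\Big).
\]
Let $N\to\infty$ and then $\Lambda\to\infty$, using \eqref{eq:fill}. We obtain
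\[
P(x)\Big(1-\rho(x)\int r_0\dd\lambda_x\Big)=0\qquad\text{for a.e.\ }x>0 .
\]
Where $\rho=0$, this gives $P=0$. Where $\rho>0$, we know that $P>0$, and \eqref{eq:le} gives $\rho\,\ell(P)=1$. Thus $\rho<\rho_*$ and $P=\Pi(\rho)$ almost everywhere.

Finally, $\Pi(\rho)\le C\rho$ outside the set $\{\rho>\rho_*/2\}$, whose measure is at most $2/\rho_*$. So $\|P\|_{L^2}\le C(1+\|P\|_\infty)$. Together with \eqref{eq:le}, this proves (i).

\step{Step 4: Proof of (ii).}
From now on $\Psi=\Psi(t,\rho_N)$ is a cylinder function. Apply (W) to the measures $\PP_N$ and the forces $\eta_k$, enlarging the probability space if necessary. Call the limit $\bar\eta(t,\rho,x,\sigma)\in L^2(\PP)$, and put $\bar b=\bar\eta-Ge_3$. By relabelling, $b_{k+j}$ converges in the sense of (W) to $\bar b\circ\tau_j$. By Lemma \ref{lem:M}(ii) and (iii), $(Mb)_k$ then converges in the same sense to $\bM\bar b$. We claim that, for almost every $(t,\rho,x)$ and with respect to $\mu_{\Pi(\rho(x))}$,
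\begin{equation}\label{eq:three}
\bar b\text{ is closed},\qquad\bM\bar b\perp\mathcal E,\qquad\rho(x)\,\E\bar b^z=-\partial_x\Pi(\rho)(x)-G\rho(x).
\end{equation}

For the first property, take $\psi$ and $a$ as in \eqref{eq:closed}, and let $\mathbf a$ be the vector field $\varphi(z_k/N)\,(\psi a)(\tau_kX)$ acting on the particles $k+1,\dots,k+n$. When the other particles are fixed, it is divergence free and compactly supported. Hence
\[
\E_N[\Psi\,\mathbf a\cdot\eta]=N\,\E_N[\mathbf a\cdot\nabla\Psi]=O(1/N).
\]
Averaging over $k$ and letting $N\to\infty$ gives \eqref{eq:closed} for $\bar\eta$, and hence for $\bar b$.

For the second, take $F\in\mathcal T$ and
\[
\Phi=\frac\Psi N\sum_k\varphi(z_k/N)F(\tau_kX),
\]
omitting the finitely many $k$ for which $F(\tau_kX)$ involves a particle outside $\{2,\dots,N-1\}$. This is a Lipschitz function, by the exchange condition in the definition of $\mathcal T$. As $\partial_t\Phi$ is bounded, \eqref{eq:weak} gives $\E_N[\nabla\Phi\cdot Mb]=O(1/N)$. Moreover,
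\[
\nabla_j\Phi=\frac\Psi N\sum_k\varphi(z_k/N)\nabla_j(F\circ\tau_k)+O(N^{-2}).
\]
In the limit we obtain $\int\Psi\,\varphi(x)\,\mathcal DF\cdot\bM\bar b\dd\PP=0$.

For the third, multiply \eqref{eq:peta} by $\Psi$, pass to the limit, and use $\E[p\,|\,t,Y]=\Pi(\rho)$.

By \eqref{eq:three} and Proposition \ref{pro:K}(ii),
\[
\rho\,\E(\bM\bar b)^z=-K(\rho)\big(\partial_x\Pi(\rho)+G\rho\big)\qquad\text{a.e.\ on }\{\rho>0\}.
\]
On $\{\rho=0\}$ we have $\partial_x\Pi(\rho)=0$ almost everywhere. This proves (ii). \qed

\section{The limit of large P\'eclet number}\label{sec:kynch}

We prove Theorem \ref{th:kynch}. By Theorem \ref{th:hydro}, it suffices to study $m^G(t,x)=m(t/G,x)$, which solves
\[
\partial_tm^G=G^{-1}\partial_x\mathcal A(\partial_xm^G)+q(\partial_xm^G).
\]
Let $m_0$ be the initial cumulative mass and $\bar q=\sup q$. Below, $o(1)$ refers to $G\to\infty$ and is uniform in $x$ and for bounded times.

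\step{Step 1: Compactness.}
Mollify $m_0$ at scale $\epsilon$, after extending it by zero. The resulting function $m_0^\epsilon$ has slope in $[0,\rho_1]$, and $|\partial_x\mathcal A(\partial_xm_0^\epsilon)|\le C_\epsilon$. Lemma \ref{lem:comp} gives
\[
m_0^\epsilon-\rho_*\epsilon-C_\epsilon t/G\ \le\ m^G\ \le\ m_0^\epsilon+\rho_*\epsilon+(\bar q+C_\epsilon/G)\,t .
\]
Thus $-o(1)\le m^G(h,\cdot)-m_0\le\bar qh+o(1)$. Comparing $m^G$ with its translates in time, we get
\[
-o(1)\le m^G(t+h,x)-m^G(t,x)\le\bar qh+o(1).
\]
Since also $0\le\partial_xm^G\le\rho_*$, a subsequence converges locally uniformly to a Lipschitz function $\bar m$. This function is nondecreasing in $t$ and $x$ and has the initial and boundary values in \eqref{eq:HJ}. The convergence is uniform in $x$, because $m_0-o(1)\le m^G\le1$.

\step{Step 2: The sediment.}
Compare $m^G(t,x)$ with the solution $m^G(t+h,x+\kappa h)-\kappa\rho_*h$. The latter is nonpositive at $x=0$. At $t=0$ it is at most
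\[
m_0(x)+(\kappa\rho_1+\bar q-\kappa\rho_*)h+o(1)\le m_0(x)+o(1),
\]
by the choice of $\kappa$. By Lemma \ref{lem:comp}, $\bar m(t+h,x+\kappa h)\le\bar m(t,x)+\kappa\rho_*h$. Consequently, if a smooth function $\varphi$ touches $\bar m$ from above or from below at an interior point, then at this point
\begin{equation}\label{eq:cone}
0\le\partial_x\varphi\le\rho_*,\qquad0\le\partial_t\varphi\le\kappa(\rho_*-\partial_x\varphi).
\end{equation}

\step{Step 3: The equation.}
If $\partial_x\varphi=\rho_*$ at the contact point, then \eqref{eq:cone} gives $\partial_t\varphi=0=q_\kappa(\rho_*)$. Now let $\partial_x\varphi<\rho_*$, and let $\bar m-\varphi$ have a strict local maximum. If $\partial_t\varphi>q(\partial_x\varphi)$, then for large $G$ the function $\varphi$ is a supersolution of the equation for $m^G$ in a fixed small rectangle around the point. By Lemma \ref{lem:comp}, $m^G-\varphi$ attains its maximum on the boundary of this rectangle. In the limit this contradicts strictness. Hence $\partial_t\varphi\le q(\partial_x\varphi)$, and with \eqref{eq:cone} we get $\partial_t\varphi\le q_\kappa(\partial_x\varphi)$. At a strict local minimum, the same argument gives $\partial_t\varphi\ge q(\partial_x\varphi)\ge q_\kappa(\partial_x\varphi)$.

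So $\bar m$ is a viscosity solution of \eqref{eq:HJ}. For a continuous Hamiltonian that depends only on the gradient, bounded uniformly continuous viscosity solutions with given initial and boundary values are unique \cite{CL}. Hence the whole family converges. At slopes below $\rho_*$ we have proved both viscosity inequalities for $q$ itself. Evaluating them, and \eqref{eq:cone}, at points of differentiability gives the last statement of the theorem. \qed

\section{Computations in a wide tube}\label{sec:wide}

We prove Theorem \ref{th:hinder}. In this section constants depend only on $R$ and $d$.

\step{Proof of (i).}
By (G3) and (G4), the groups of particles between successive gaps larger than $d$ are independent, and a group of $j$ particles has weight proportional to $\lambda^je^{-P(z_j-z_1)}$ for some $\lambda=\lambda(P)$. Thus $\mu_P$ is the Palm distribution of the grand-canonical hard-sphere gas in $\omega'\times\R$ with activity $\lambda$. Small $\phi$ corresponds to small $\lambda$. Let $n$ be the density of the gas in $\R^3$ with the same activity. The convergent Mayer expansion \cite[Chapter 4]{Rue} gives the following for the correlation functions in the tube, uniformly in $W$:
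\begin{align*}
n_1(x)&=n+O\big(ne^{-c\dist(y,\partial\omega)}\big),\\
n_2(x,x')-n_1(x)n_1(x')&=-n_1(x)n_1(x')\1_{|x-x'|<d}+O\big(n^3e^{-c|x-x'|}\big),
\end{align*}
where $x=(y,z)$. In particular $\rho=n|\omega|(1+O(1/W))$.

Let $F_i=e_3$ if $0\le z_i\le h$, and $F_i=0$ otherwise. By Proposition \ref{pro:K}(i), Campbell's formula and Lemma \ref{lem:M}(ii),
\[
K\le\langle e_3,\bM e_3\rangle=\lim_{h\to\infty}\frac{\E[F\cdot MF]}{h\rho}.
\]
As in \cite{HH}, let $v$ be the Stokes flow in the tube generated by spreading each force $F_i$ uniformly over $\partial B_i$. Dropping the rigidity constraint in \eqref{eq:M} gives
\[
\E[F\cdot MF]\le\|\nabla\E v\|_{L^2}^2+\E\|\nabla(v-\E v)\|_{L^2}^2 .
\]

The mean force density differs from a vertical field that depends only on $z$ by $O(ne^{-c\dist(y,\partial\omega)})$, and both are supported in $-R\le z\le h+R$. That field is a gradient and is absorbed by the pressure. This is the backflow. Hardy's inequality in $\omega$ then gives $\|\nabla\E v\|^2_{L^2}\le Cn^2W(h+1)$, which contributes $O(1/W)$ to the bound on $K$.

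By the variational principle, the energy of $v-\E v$ can only increase if the tube is replaced by $\R^3$. Let $\Gamma$ be the $e_3\otimes e_3$ entry of the Oseen tensor, convolved twice with the uniform probability measure on $\partial B_R(0)$. It is bounded, and $\Gamma(0)=V^{\St}$. Expressing the covariance of the point process through $n_1$ and $n_2$, we find
\[
K\le V^{\St}-n\int_{|x|<d}\Gamma\dd x+C\Big(n^2+\frac1W\Big).
\]
By isotropy, in this integral the Oseen entry may be replaced by one third of the trace, that is, by $\frac23(4\pi|x|)^{-1}$. The Newtonian potential of $B_d(0)$ at an interior point $w$ is $d^2/2-|w|^2/6$. Under the double convolution, $|w|\le2R<d$ and $|w|^2$ has mean $2R^2$. Therefore
\[
n\int_{|x|<d}\Gamma\dd x=\frac{2n}3\Big(\frac{d^2}2-\frac{R^2}3\Big)=V^{\St}\,\frac{4\pi R^3n}3\Big(\frac{3d^2}{2R^2}-1\Big),
\]
which proves (i).

\step{Proof of (ii).}
Let $M_1(y)$ be the mobility of a single sphere in the infinite tube. As $P\to0$, all gaps tend to infinity and $y_0$ becomes uniform on $\omega'$. By Lemma \ref{lem:M}, $\|\bM e_3-M_1(y_0)e_3\|\to0$. By \eqref{eq:M}, we have $M_1\le V^{\St}\mathrm{Id}$, and $M_1(y)\to V^{\St}\mathrm{Id}$ as $\dist(y,\partial\omega)\to\infty$. So $\|\bM e_3-V^{\St}e_3\|\to0$ in the iterated limit.

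The minimizer $\xi^*$ in \eqref{eq:K} satisfies $c\|\xi^*\|^2\le K\le\langle e_3,\bM e_3\rangle$, where $c$ does not depend on $W$, and $\langle\xi^*,e_3\rangle=1$. Hence
\[
K=\langle\xi^*,\bM\xi^*\rangle\ge2\langle\xi^*,\bM e_3\rangle-\langle e_3,\bM e_3\rangle\longrightarrow V^{\St}.
\]
This completes the proof. \qed

\end{document}
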